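\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Common zeros of Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
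Let $E_k$ be the Eisenstein series of even weight $k$ for $\SL_2(\Z)$. We prove that two Eisenstein series of distinct weights have no common zero outside the orbits of $i$ and $e^{\pi i/3}$. Equivalently, at most one of the invariants $G_4,G_6,G_8,\dots$ of a lattice vanishes, unless the lattice is square or hexagonal. We then extend this to all iterated derivatives of Eisenstein series, with a single exception, forced by $E_8=E_4^2$. The proof is $2$-adic, apart from three residual cases which are settled at the primes $3$ and $7$.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

\subsection{The Eisenstein series}
For a lattice $\Lambda\subset\C$ and an even integer $k\ge4$, let $G_k(\Lambda)$ be the sum of the $(-k)$-th powers of the non-zero elements of $\Lambda$. The Weierstrass function of $\Lambda$ is
\[
\wp(u)=u^{-2}+\sum_{m\ge2}c_mu^{2m-2},\qquad c_m=(2m-1)G_{2m}(\Lambda).
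\]
For $z$ in the upper half-plane $\mathfrak H$ we have $G_k(\Z+z\Z)=2\zeta(k)E_k(z)$, where
\[
E_k(z)=1-\frac{2k}{B_k}\sum_{n\ge1}\si_{k-1}(n)q^n,\qquad q=e^{2\pi iz}.
\]
For $k=2$ this series defines the quasi-modular form $E_2$. A point of $\mathfrak H$ is \emph{elliptic} if it lies in the orbit of $i$ or of $e^{\pi i/3}$ under $\SL_2(\Z)$.

Subsection 1.2 reviews earlier work, and our results are stated in subsections 1.3 and 1.4.

\subsection{Earlier results on the zeros of $E_k$}
Let $k\ge4$. Rankin and Swinnerton-Dyer \cite{RSD} proved that the non-elliptic zeros of $E_k$ are simple and equivalent to points of modulus $1$. Moreover $E_k(i)=0$ if and only if $4\nmid k$, and $E_k(e^{\pi i/3})=0$ if and only if $3\nmid k$. Different weights have since been compared in two ways.

$a)$ Nozaki \cite{N} proved that the zeros of $E_k$ and $E_{k+12}$ interlace. For any $l>k$, there is a zero of $E_l$ between any two zeros of $E_k$ on the arc $\pi/2<\arg z<2\pi/3$ of the unit circle \cite{FGL}. The location of the zeros is used in \cite{GKP} to find all monomial relations between Eisenstein series.

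$b)$ Let $\varphi_k\in\Q[X]$ be the monic polynomial whose roots are the $j$-invariants of the non-elliptic zeros of $E_k$. It is expected to be irreducible when it is not constant. Gekeler \cite{Ge} checked this for $k\le446$, and Gonz\'alez \cite{Go} proved it for $k=12\cdot2^n$; see \cite{CJ} for further $2$-adic work.

Together with \cite{GKP}, irreducibility would imply that the $\varphi_k$ are pairwise coprime. We do not prove irreducibility, but we prove this consequence for all weights.

\subsection{Common zeros of two Eisenstein series}

\begin{theorem}\label{T1}
Let $k$ and $l$ be distinct even integers $\ge4$. Every common zero of $E_k$ and $E_l$ in $\mathfrak H$ is elliptic.
\end{theorem}

By subsection 1.2, this can be restated as follows.

\begin{corollary}
$a)$ If a lattice $\Lambda$ is neither square nor hexagonal, at most one of the numbers $G_k(\Lambda)$ is zero.

$b)$ For $k\ne l$, the forms $E_k$ and $E_l$ have no common zero in $\mathfrak H$ if and only if $24$ divides $kl$.
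\end{corollary}

Here is how the proof is arranged. In section 2 we show that $G_{2m}$ is, up to a constant, a $2$-adic perturbation of $e_1^m+e_2^m+e_3^m$, where the $e_i$ are the values of $\wp$ at the half-periods. For the power sums themselves, the analogue of Theorem \ref{T1} is a theorem of Beukers \cite{Be}; it rests on Diophantine approximation and is not used here. In sections 3 and 4 we treat $m$ as a $2$-adic variable, following Skolem's method. Each binary digit of the equations then gives an algebraic condition in characteristic $2$, an idea familiar from the work of Raynaud and Buium on torsion points of curves. These conditions show that $\gcd(\varphi_k,\varphi_l)$ has degree at most $3$, and is trivial unless $(k,l)$ lies in one of three families. We dispose of these families in section 5.

\subsection{Common zeros of iterated derivatives}
Gun and Oesterl\'e \cite[Theorem 7]{GO} proved that, for $r\ge1$, the derivatives $E_k^{(r)}$ and $E_k^{(r+1)}$ have no common zero. In section 6 we combine their method with Theorem \ref{T1} to treat every pair of derivatives.

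\begin{theorem}\label{T2}
At a non-elliptic point of $\mathfrak H$, at most one of the functions $E_k^{(r)}$ vanishes, where $k\ge2$ is even, $r\ge0$ and $(k,r)\ne(8,1)$.
\end{theorem}

The pair $(8,1)$ has to be left out because $E_8'=2E_4E_4'$.

\section{Eisenstein series as sums over points of order 2 or 3}

\subsection{A trace formula}
Put $A=-15G_4$ and $B=-35G_6$, so that $(\wp'/2)^2=\wp^3+A\wp+B$. Instead of $j$ we use the invariant
\[
x=A^3/B^2,\qquad j=6912x/(4x+27).
\]
Let $\cZ_k$ be the set of values of $x$ at the non-elliptic zeros of $E_k$. Since $G_k$ is an isobaric element of $\Q[A,B]$, this is a finite, Galois-stable set of non-zero algebraic numbers. We may therefore study it in $\C_p$, and rescale $(A,B)$ to $(\mu^2A,\mu^3B)$ at will. We write $v$ for the valuation of $\C_p$, with $v(p)=1$, and $\cO$ for its valuation ring.

\begin{lemma}\label{L1}
Let $p\in\{2,3\}$ and $k=2m\ge4$. Let $e_1,\dots,e_{p+1}$ be the values of $\wp$ at the points of order $p$, and $\tau_i=3+A/e_i^2$. Then $G_k$ is a non-zero constant multiple of
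\[
\Phi_m=\sum_i e_i^mW_m(\tau_i),
\]
where $W_m(\tau)=U(4\tau/9)$ if $p=2$ and $W_m(\tau)=U(3\tau/8)$ if $p=3$. The polynomial $U\in1+t\Z_p[t]$ has degree at most $m/2$, resp.\ $2m/3$, and satisfies
\begin{align}
U(w^2)&=\Av\Big((1+3w)^mU\Big(\frac{8w(1+w)}{(1+3w)^2}\Big)\Big)&&(p=2),\label{fe2}\\
U(w^3)&=\Av\Big((1+2w)^kU\Big(\frac{9w(1+w+w^2)}{(1+2w)^3}\Big)\Big)&&(p=3).\label{fe3}
\end{align}
Here $\Av$ keeps the terms whose degree in $w$ is divisible by $p$.
\end{lemma}

The form $f(z)=E_k(z)-p^{k-1}E_k(pz)$ has level $p$ and a non-zero constant term, and $f(pz)$ is the mean of the $p$ functions $f(z+j/p)$. We use the classical description of the forms of level $p$ by theta series, for which see \cite{BBG} when $p=3$.

For $p=2$, put $e=\theta_3^4+\theta_2^4$ and $t=4\theta_2^4\theta_3^4/e^2$, where $\theta_3=\sum q^{n^2}$ and $\theta_2=\sum q^{(n+1/2)^2}$. With $w=\theta_2^4/(2e(2z))$ we have
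\[
t(2z)=w^2,\quad e(z)=(1+3w)e(2z),\quad t(z)=\frac{8w(1+w)}{(1+3w)^2},\quad E_4(2z)=e^2\big(1-\tfrac34t\big).
\]
For $p=3$, put $e=a^2$ and $t=c^3/a^3$, where $a$ and $c$ are the cubic theta series. With $w=(c/a)(3z)$ we have
\[
t(3z)=w^3,\quad a(z)=(1+2w)a(3z),\quad t(z)=\frac{9w(1+w+w^2)}{(1+2w)^3},\quad E_4(3z)=e^2\big(1-\tfrac89t\big).
\]
In both cases $f$ is proportional to $e^mU(t)$, where $U\in1+t\Q[t]$ satisfies the degree bound. Translating $z$ by $1/p$ multiplies $w$ by $e^{2\pi i/p}$, whence \eqref{fe2} and \eqref{fe3}. The argument of $U$ on the right is divisible by $p$, so comparing Gauss norms shows that $U\in\Z_p[t]$.

For $\Lambda=\Z+pz\Z$ we have $\wp(z)=-\pi^2e/3$ and $A=-\pi^4E_4(pz)/3$, which gives the relation between $t$ and $\tau$. The terms of $\Phi_m$ are therefore proportional to the numbers $G_k(\Lambda')-p^{k-1}G_k(\Lambda)$, where $\Lambda'\supset\Lambda$ has index $p$. These add up to $(p-p^{k-1})G_k(\Lambda)$.

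\subsection{Dependence on the weight when $p=2$}
The next lemma is an explicit form of the analyticity of the $2$-adic Eisenstein family; compare \cite{CST}. Put $W_0=W_1=1$ and $\cR=\Z_2\langle\tau\rangle[[\nu]]$, where $\langle\ \rangle$ denotes restricted power series.

\begin{lemma}\label{L2}
Let $\eps\in\{0,1\}$. For $n=\eps+\nu$ with $\nu$ even, $W_n(\tau)$ is given by an element of $1+2\nu\cR$. Its logarithm $L_n\in2\nu\cR$ satisfies
\[
L_n\equiv2(n^2-n)\tau+4(n^4-n)\tau^2\pmod{16\nu\cR}.
\]
\end{lemma}

With $\tau=r^2$, equation \eqref{fe2} reads
\[
W(r^2)=\Av\big((1+2r)^n\,W(4r(3+2r)/(1+2r)^2)\big).
\]
Since $(1+2r)^n\in1+2\Z_2\langle r\rangle[[\nu]]$, the right side is a contraction of $1+\tau\cR$. Its fixed point $W$ specializes to the $W_n$, is $\equiv1\bmod2$, and equals $1$ at $\nu=0$. Modulo $16$, the inner factor is $1+8\kappa r$ with $\kappa\in\Z_2[[\nu]]$. Hence
\[
W\equiv\Av(1+2r)^n=(1-4\tau)^{n/2}\cosh n\theta\pmod{16},
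\]
where $\tanh\theta=2r$. Finally $\theta^2\equiv4\tau\bmod32$, and $\log\cosh n\theta\equiv n^2\theta^2/2-n^4\theta^4/12\bmod32$.

\section{Common zeros at the prime 2}

\subsection{Statement of the result}
In sections 3 and 4 we take $p=2$, we fix distinct weights $k=2m$ and $l=2m'$, and we prove the following proposition.

\begin{proposition}\label{P1}
Let $x\in\cZ_k\cap\cZ_l$. Up to exchanging $k$ and $l$, one of the following holds.

$a)$ $v(x)=-1$, $k\equiv l\equiv4\bmod8$, and either $k\equiv l\bmod16$ or $k=20$.

$b)$ $v(x)=1$ and $(k,l)\equiv(28,26)$, $(28,32)$ or $(26,32)\bmod48$.

$c)$ $v(x)=0$ and $(k,l)\equiv(36,2)\bmod56$.

\noindent There is at most one $x$ of kind $a)$, at most one of kind $b)$, and there are $0$ or $2$ of kind $c)$.
\end{proposition}

\subsection{The case $v(x)<0$}
We may take $(e_1,e_2,e_3)=(\eps,1-\eps,-1)$, with $v(x)=-2v(\eps)$. By Lemma \ref{L1}, $\Phi_m$ lies in $\Z_2[\eps]$ and is congruent to $\eps^m+(1-\eps)^m+(-1)^m$ modulo $4$. If $m$ is odd, $\Phi_m/\eps$ is a polynomial with odd constant term, and cannot vanish at $\eps$. So $m$ is even. Let $i=v(m)$. The Newton polygon shows that $m\ne2^i$, and that $\Phi_m$ has $2^i$ roots of positive valuation, all of valuation $2^{-i}$. Thus $v(m')=i$ as well.

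The number $W_m(\tau_1)$ is a unit, since $v(4\tau_1)>0$. Taking logarithms in the equation $\Phi_m=0$, we find that
\[
\log(1-\eps)+\big(L_m(\tau_2)-L_m(\tau_3)\big)/m
\]
has valuation $2^{-i}m-i$. Suppose $m<m'$ and subtract the same quantity for $m'$. As $v(\tau_2-\tau_3)=2^{1-i}$, Lemma \ref{L2} gives
\[
v(m'-m)+1+2^{1-i}=2^{-i}m-i.
\]
Hence $i=1$ and $v(l-k)=k/4-2$, so we are in case $a)$. The two roots $\eps$ correspond to the exchange of $e_2$ and $e_3$, and give the same $x$.

\subsection{Preliminaries when $v(x)\ge0$}
We may now assume that the $e_i$ are units. Vectors such as $e=(e_i)$ and $\tau=(\tau_i)$ are multiplied coordinatewise. We write $\Tr Y$, $q(Y)$, $p(Y)$ for the three elementary symmetric functions of a vector $Y$, we put $\pr XY=\Tr XY$, and $X\sim Y$ means that $X$ and $Y$ are proportional. Let $\F$ be the residue field, viewed inside $\cO/2$, and $[\ ]$ the Teichm\"uller lift. We omit the brackets on terms which matter only modulo $2$.

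On the plane $V\subset\F^3$ of vectors of trace $0$, the form $\pr{\ }{\ }$ is alternating and non-degenerate, and
\begin{equation}\label{id}
\begin{gathered}
Y^3=q(Y)Y+p(Y),\qquad \pr Y{Y^2}=p(Y),\\
q(X+Y)=q(X)+q(Y)+\pr XY,\qquad q(XY)=q(X)q(Y)+\pr XY^2.
\end{gathered}
\end{equation}
We call $Y\in V$ \emph{special} if $q(Y)=0$, that is if $Y\sim\zeta^{\pm1}$, where $\zeta$ is the vector of cube roots of unity. Newton's formulae, applied to lifts of $Y^{1/4}$ and $Y^{1/8}$, give modulo $8$
\begin{equation}\label{teich}
\begin{aligned}
\Tr[Y]&\equiv[\Tr Y]+2\big[\sqrt{q(Y)}\big]+4\big(q(Y)\Tr Y^2+p(Y)\Tr Y\big)^{1/4}&&(Y\in\F^3),\\
\tfrac12\Tr[Y]&\equiv\big[\sqrt{q(Y)}\big]+4\big(p(Y)\sqrt{q(Y)}\big)^{1/4}&&(Y\in V).
\end{aligned}
\end{equation}
The first formula also serves to add Teichm\"uller lifts.

Let $\om\in V$ be the reduction of $e$; it is special if and only if $v(x)>0$. Put $\hat e=e/[\om]$. Since $(\om,\om^2)$ is a basis of $V$, we can scale $e$ so that
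\[
\hat e\equiv1+z\om\pmod2,\qquad\delta:=v(z)>0.
\]
Let $F(n)=\hat e^{\,n}W_n(\tau)$. A \emph{solution} is a pair $(\Om,n)$, where $n\ge0$ is an integer and $\Om\in V$ has non-zero coordinates and is taken up to a scalar, such that $\Tr[\Om]F(n)=0$. By hypothesis $(\om^m,m)$ and $(\om^{m'},m')$ are solutions. There are also the \emph{trivial solutions} $(\om,1)$ and $(\zeta^{\pm1},0)$. A vector has \emph{direction} $Y\in\F^3\setminus\{0\}$ if one of its scalar multiples reduces to $Y$.

In the next two lemmas, $(\Om,n)$ and $(\Om,n')$ are distinct solutions with $c=v(n'-n)\ge1$. We put $Q=[\Om]F(n)$ and $\pi=F(n')/F(n)-1$, so that $\Tr Q=\Tr Q\pi=0$.

\begin{lemma}\label{L3}
Suppose $\delta<1$, and let $r$ be the least integer with $2^r\delta\ge1$.

$a)$ We have $v(\pi)=2^c\delta$ if $c\le r$, and $v(\pi)=2^r\delta+c-r$ otherwise. The vector $\pi$ has direction $\Om$. Moreover $\Om\sim\om^{2^{\min(c,r)}}$, except when $2^r\delta=1$ and $c>r$; in that case $\Om\sim\al+\al^2$, where $\al$ is the reduction of $(z[\om])^{2^r}/2$.

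$b)$ If $v(\pi)>1/2$, there is no third solution $(\Om,n'')$ with $v(n''-n)\ge c$.
\end{lemma}

Squaring a vector $1+y$ doubles $v(y)$ and squares the direction of $y$ when $v(y)<1$. It adds $1$ to $v(y)$ and preserves the direction when $v(y)>1$, and it turns $1+2\al$ into $1+4(\al+\al^2)$. This gives the valuation and direction of $\hat e^{\,n'-n}-1$. The valuation is less than $c+1$, whereas $W_{n'}/W_n\equiv1\bmod2^{c+1}$. The direction is orthogonal, hence proportional, to $\Om$. This proves $a)$.

Let $\theta=(n''-n)/(n'-n)\in\Z_2$. By Lemma \ref{L2}, $F(n'')/F(n)\equiv(1+\pi)^\theta$ modulo $2^{2c+1}\theta(\theta-1)$. The vector $(F(n'')/F(n)-1-\theta\pi)/(\theta(\theta-1))$ therefore has dominant term $\pi^2/2$. It is orthogonal to $Q$, so $p(\Om)=\pr\Om{\Om^2}=0$, which is absurd.

\begin{lemma}\label{L4}
Suppose that $F(n)=1+2\gamma$ with $\gamma$ integral, and that $n'=(1+2\eta)n$ with $\eta\in\Z_2$. If $n$ is odd, put $\la_+=\frac12\log F(n)+\tau-2\tau^2$. Then
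\begin{equation}\label{sk}
\Tr Q\la_++2\eta\Tr Q(\tau+\la_+^2)\equiv0\pmod8.
\end{equation}
If there are two such $n'$, then $\Tr Q(\tau+\la_+^2)\equiv0\bmod4$. If $n$ is even, \eqref{sk} holds modulo $4$ with $\tau$ replaced by $0$. In all cases
\begin{equation}\label{ent}
\tfrac12\Tr Q\log F(n)\equiv-\tfrac12\Tr[\Om]+\Tr[\Om](\gamma^2+2\gamma^3-2\gamma^4+4\gamma^5)\pmod8.
\end{equation}
\end{lemma}

Indeed $1+\pi=\exp(4\eta\Lambda)$, where $2\Lambda=\log F(n)+nn'(L_{n'}/n'-L_n/n)/(n'-n)$. By Lemma \ref{L2}, $\Lambda\equiv\la_++2\eta\tau\bmod8$ for odd $n$, and $\Lambda\equiv\frac12\log F(n)\bmod4$ for even $n$. Now $\pi/(4\eta)\equiv\Lambda+2\eta\Lambda^2\bmod8$. These are congruences between power series in $\eta$, so we may also take a divided difference. For \eqref{ent}, expand $(1+2\gamma)\log(1+2\gamma)$ and use $\Tr Q=0$.

\subsection{The case $v(x)>0$}
We may take $e=\zeta+z\zeta^2$. Then $x=-27z^3/(1+z^3)^2$ and
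\[
\Phi_m=3\sum_{a\equiv-m\ (3)}\gamma_az^a,\qquad\text{where }\sum_{a\ge0}\gamma_az^a=(1+z)^mW_m\Big(3-\frac{3z}{(1+z)^2}\Big).
\]
Write $m=\eps+2^i+2^j+\cdots$ in base $2$, with $\eps\in\{0,1\}$ and $1\le i<j<\cdots$. By Lemma \ref{L2}, $\gamma_a\equiv\binom ma\bmod2^{i+1}$. There is no root if $3\mid m$ or $m\equiv5\bmod6$, as the first coefficient is then odd.

If $m\equiv1\bmod6$, the Newton polygon passes through the points $(a_s,i-s)$ for $1\le s\le i$, where $a_s\in\{2^s,2^s+1\}$ is $\equiv2\bmod3$. If $m$ is even, it passes through the points $(2^s,i-s)$ with $0\le s\le i$ and $2^s\equiv-m\bmod3$. When the last of these is $(2^{i-1},1)$ and $m\ne2^i$, it goes on to $(2^j,0)$ or to $(2^i+2^j,0)$, according as $j-i$ is odd or even. With $J_s=2^s-(-1)^s$, there are thus three possibilities:
\begin{itemize}
\item[(i)] $m\equiv1\bmod6$ and $1/\delta=J_s$, with $1\le s<i$;
\item[(ii)] $m$ is even and $1/\delta=3\cdot2^{s-1}$, with $0\le s\le i-2$ and $2^s\equiv-m\bmod3$;
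\item[(iii)] $m$ is even, $m\equiv2^i\bmod3$ and $1/\delta=2^{i-1}J_{j-i+1}$.
\end{itemize}

\emph{Exponents of the same kind.} Then $m\equiv m'\bmod3$. In kinds (i) and (ii), this contradicts Lemma \ref{L3} $b)$, applied with a trivial solution as $(\Om,n)$. In kind (iii), $m$ and $m'$ have the same $i$ and $j$. The integer $r$ is the element of $\{j,j+1\}$ for which $r-i$ is odd, and Lemma \ref{L3} $a)$ gives $\zeta^{2^i}\sim\zeta^{2^r}$, which is false.

\emph{Different kinds, $\delta=1/3$.} Let $Y=z^3/2$. The residual polynomial of the relevant side is $1+Y+Y^2$ for $m\equiv1\bmod 24$, it is $1+Y$ for $m\equiv13$ or $14$, and it is $1+Y^2$ for $m\equiv16$. This leads to case $b)$, with only one value of $x$.

\emph{Kinds {\rm(iii)} and {\rm(i)}, $\delta\ne1/3$.} Here $1/\delta=J_s$ with $s\ge3$, and $m\equiv2+2K\bmod4K$, where $K=2^{s-1}$. Modulo $(4,2z^{2K},z^{4K})$ we have $\sum\gamma_az^a\equiv(1+z)^2(1+2z^K+z^{2K})$. Keeping the exponents $\equiv1\bmod3$, we get modulo $z^K$
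\[
z^{J_s}/2\equiv1+z^{K-1}\quad(s\text{ odd}),\qquad z^{J_s}/2\equiv1\quad(s\text{ even}).
\]
On the other hand $\pi=F(m')/F(1)-1$ is proportional to
\[
(z\zeta)^{4K}+2(z\zeta)^{2K}+4(z\zeta)^K+O(2z^{3K+1}).
\]
So $\Tr e\pi=0$ gives $z^{J_s}/2\equiv1$ for odd $s$, and $z^{J_s}/2\equiv1+z^{K-2}$ for even $s$. This is a contradiction.

\emph{Kinds {\rm(iii)} and {\rm(ii)}, $\delta\ne1/3$.} Here $1/\delta=3I$ with $I=2^{i-1}\ge2$. Let $Y=z^{3I}/2$. In $\Phi_m$, the terms of degree $I$ and $4I$ have valuation $4/3$, and all others have valuation at least $7/3$. Hence $Y\equiv1\bmod2$ and $Y^2\equiv1\bmod4$. Now divide $\Phi_{m'}$ by its term of degree $2I$. Modulo $4$ only the degrees $2I$, $8I$ and $I/2$ survive. The first two contribute $1+\kappa Y^2$ with $\kappa\in\Z_2^\times$, whose valuation is $1$ or at least $2$. The third has valuation $3/2$. So $\Phi_{m'}\ne0$, a contradiction.

\subsection{The case $v(x)=0$ and $\delta<1$}
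Now $\om$ is not special. We sort the non-trivial solutions $(\Om,n)$ into four types:
\[
\begin{array}{ll}
\mathrm O:\ n\text{ odd},\ \Om\sim\om;&\mathrm E:\ n\text{ even},\ \Om\text{ special};\\
\mathrm O':\ n\text{ odd},\ \Om\not\sim\om;\qquad&\mathrm E':\ n\text{ even},\ \Om\text{ not special}.
\end{array}
\]
A solution of type O or E is always paired with the trivial solution having the same $\Om$, which plays the role of $(\Om,n)$ in Lemmas \ref{L3} and \ref{L4}.

Type $\mathrm O'$ does not occur when $\delta<1$, since the term $z\pr\Om\om$ would dominate. Type E forces the exceptional case of Lemma \ref{L3} $a)$. In type O we have $Q=e\equiv\om+z\om^2$, so
\begin{equation}\label{dag}
\pi\text{ is not proportional to a vector }[\om]^{2^h}+o(z).
\end{equation}
In particular $v(\pi)>1/2$ in both types. By Lemma \ref{L3}, our two solutions cannot both be of type O or E. We may therefore assume that $(\Om,m)$ has type $\mathrm E'$. Let $(\Om',m')$ be the other one.

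Write $m=2^i+2^j+\cdots$ and $I=2^{i-1}$. The equation $\Phi_m=0$ gives $(\Tr e^{m/2})^2\equiv2q(e^{m/2})\bmod4$, and $q(e^{m/2})$ is a unit. Hence $\delta=1/N$, where $N$ is the least $a$ with $\binom ma\pr\Om{\om^a}\ne0$ in $\F$. We have $N=2^i$ if $\Om\not\sim\om^{2^i}$, $N=2^j$ if $\Om\sim\om^{2^i}\not\sim\om^{2^j}$, and $N=2^i+2^j$ otherwise. Moreover $u=z^N/2$ satisfies
\begin{equation}\label{u1}
u\equiv u_0+u_1z^I\pmod{z^{2I}},\qquad u_0=\frac{\sqrt{q(\Om)}}{\pr\Om{\om^N}},\quad u_1=\frac{\pr\Om{\om^I}}{\pr\Om{\om^N}}.
\end{equation}
If $N>2I$, then $u_1\ne0$ and $N\ge4I$. If $N=2I$, then $u_1$ determines $\Om$.

In the exceptional case of Lemma \ref{L3} $a)$ we have $N=2^r$ and $\al=u_0\om^N$. Then $\hat e^N=1+2\gamma$ with $\gamma\equiv(z\om)^{N/2}+u\om^N$, and $\Tr Q\pi=0$ gives $\pr Q{\gamma+\gamma^2}\equiv0$, that is
\begin{equation}\label{u2}
\pr Q{(z\om)^{N/2}+u\om^N+u^2\om^{2N}}\equiv0\pmod2.
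\end{equation}

\emph{$(\Om',m')$ has type $\mathrm E$.} By \eqref{u2}, $u\equiv u_0+z^{N/2}\pr{\Om'}{\om^{N/2}}/\pr{\Om'}{\om^N}\bmod2$. Comparing with \eqref{u1}, we get $N=2I$ and $\Om\sim\Om'$, which is absurd.

\emph{$(\Om',m')$ has type $\mathrm E'$.} By \eqref{u1}, the two solutions have the same $I$ and the same $\Om$, and also the same $j$ if $N>2I$. We apply Lemma \ref{L3} to them. If $N=2^i+2^j$, it gives $\Om\sim\om^{2^{j+1}}\sim\Om^2$, which is false. If $N=2^j$, the coefficient of $z^I$ in \eqref{u2} is $u_1\pr\Om{\om^N}\ne0$.

So $N=2I$, and we may take $\Om=\al+\al^2$. Put $p=p(\al)$ and $q=q(\al)$. The relation $\pr\Om\al^2=q(\Om)$ reads $(p+q)(1+p+q)=0$, and $p(\Om)=p(1+p+q)\ne0$. Thus $p=q$. By \eqref{u1}, $F(m)=1+2\gamma$ with $\gamma\equiv\al+f\Om\bmod2$ and $v(f)=1/2$. Write $(z\om)^{N/2}\equiv f(\Om+\eps\al)$ with $\eps\in\F$, so that $u\om^N\equiv(1+\eps f)\al$. Squaring gives $\eps^2=1+p$ and $[p]f^2\equiv2(1+\eps f)\bmod4$. Lemma \ref{L4} now yields
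\[
2(1+p+\eta p)+2(\eps+p)f\equiv0\pmod4.
\]
Hence $p=1$ and $\eps=p$, which contradicts $\eps^2=1+p$.

\emph{$(\Om',m')$ has type $\mathrm O$.} Outside the exceptional case of Lemma \ref{L3} $a)$, either $N=2$ and $\om\sim\om^2$, which is false, or $N\ge4$. In the latter case, $N$ being even, the binomial expansion shows that $\pi$ is proportional to $[\om]^{2^{\min(c,r)}}+O(z^2)$, contrary to \eqref{dag}. So \eqref{u2} holds, with $Q\equiv\om+z\om^2$.

Suppose $N\ge4$, and scale $\om$ so that $\om=\al+\al^2$. By \eqref{u2}, the coefficient of $z$ in $u/u_0$ is $p(\om)/\pr\om\al\ne0$. So $I=1$ and $\Om\sim\om^2$, and \eqref{u1} gives $\pr\om\al=q(\om)=\pr{\om^2}\al$. This means $p(\al)q(\al)=0$, which is false.

Hence $N=2$. Scale $\om$ so that $u_0=1$. Then \eqref{u2} gives $q(\om)=1$ and $u_1=p(\om)$, and \eqref{u1} gives $\Om\sim\om+u_1\om^2$ and $p(\om)=1$. So $\om^3+\om+1=0$ and $\Om\sim\om^4$. It follows that $m\equiv18$ and $m'\equiv1\bmod28$, and we are in case $c)$. The function $\Phi_m$ has exactly $N=2$ zeros in the residue disc of $x=1$. They are conjugate, because $v(x-1)=1/2$.

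\section{End of the proof of Proposition \ref{P1}}

It remains to exclude the case $v(x)=0$, $\delta\ge1$. All the traces in this section are evaluated by \eqref{id} and \eqref{teich}.

\subsection{The first binary digit}
Scale $\om$ so that $q(\om)=p(\om)$. This common value is the reduction of $x$; we denote it again by $x$, and put $w=\sqrt x$. Then $\om^4=x(\om+\om^2)$ and $\tau\equiv1+x+\om+\om^2\bmod2$. Since $\Tr e=0$, we can scale $e$ so that
\[
\hat e=1+2\al,\qquad\al\equiv\si\om+\om^2/w\pmod2,\qquad\si\in\cO/2.
\]
Put $s=\si+1$ and $\la_-=\frac12\log\hat e-\tau-2\tau^2$. Modulo $2$ and constant vectors, $\la_-$ and (for odd $n$) $\la_+$ are both congruent to
\[
\la=\si\om+(\si^2+1/w)\om^2,
\]
whose reduction is not zero.

A solution satisfies $n\pr\Om\al\equiv\sqrt{q(\Om)}\bmod2$. So type $\mathrm E'$ does not occur, and type $\mathrm O'$ forces $\si\in\F$ and $\Om\sim xs^2\om+\om^2$. For a solution $(X,2\eta)$ of type E, Lemma \ref{L2} gives $F(2\eta)=\exp(4\eta\Lambda)$ with $\Lambda\equiv\la_-+2\eta\tau\bmod8$, whence
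\begin{equation}\label{ev}
\Tr[X]\la_-+2\eta\Tr[X](\tau+\la_-^2)\equiv0\pmod8.
\end{equation}
In particular $\pr X\la=0$. This equation is separable in $\si$, so $\si\in\F$ here too. In type O, \eqref{sk} gives $\pr\om\la=0$. Hence the pair of types (O,\,E) is impossible, and two solutions of type E have the same $X$. Five pairs of types remain.

\subsection{A base point}
Let $\si\in\F$. Put $\al_0=\si\om+\om^2/w$, $\Om=xs^2\om+\om^2$ and
\[
q=q(\al_0)=xs^2+w\si,\qquad p=p(\al_0)=x\si s^2+w.
\]
To a vector $X=y\om+\om^2$ we attach the numbers
\[
a=\si+y/w,\quad b=1+ys^2,\quad c=1+y,\quad b'=y+xs^4c,\quad c'=y+xc.
\]
They are the pairings of $X/x$ with $\al_0$, $\al_0^2$, $\tau$, $\al_0^4$, $\tau^2$. The vector $xX/\om^2=X(x+\om+\om^2)$ has elementary symmetric functions $xc$, $x^2$, $xp(X)$.

The linear equations $\Tr e=\Tr[\Om]\hat e=0$ define a point $e^\circ$, up to a scalar. At this point
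\[
\al\equiv\frac{[\al_0]}{1-2[\sqrt q]}+4\al_2,\qquad A\equiv[x]\big(1+2[\si]+4(x^{-1/4}+s\sqrt q+q)\big)\pmod8,
\]
where $\al_2\in V$ is defined by $\pr Y{\al_2}^4=(1+p)p(Y)\pr Y{\al_0}$ for $Y=\om$ and $Y=\Om$. The formula for $A$ comes from $A=-\frac12\Tr e^2$.

Choose $d\equiv e^\circ(1+2\om)\bmod4$ with $\Tr e^\circ d=0$. Up to a scalar, every $e$ with the given $\si$ is $e^\circ(1+4\rho d)$ for some $\rho\in\cO$. Modulo $8$ and constant vectors, passing from $e^\circ$ to $e$ has the effect
\begin{equation}\label{shift}
\tau\mapsto\tau+4\rho(\om+\om^2),\qquad\la_-\mapsto\la_--2\rho e^\circ+4\rho^2\om^2.
\end{equation}
By Lemma \ref{L2}, $F(1+2\eta')\equiv\hat e(1+4\eta'\la_-+8\eta'\la_-^2)\bmod16$. So if $(\Om,1+2\eta')$ is a solution, then
\begin{equation}\label{rho}
\rho\equiv\eta'\,\frac{\Tr[\Om]\hat e(\la_-+2\la_-^2)}{\Tr[\Om]\hat ed}\pmod4,
\end{equation}
the right side being evaluated at $e^\circ$. In particular $\rho\equiv\eta'\pr\Om\la/x\bmod2$.

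\subsection{Two odd exponents}
Consider first a solution of type O. Write $\al\equiv\al_0+f\om\bmod2$, with $\al_0$ as above and $v(f)>0$. The relation $\pr\om\la=0$ gives $w=\si^{-2}$ and $f^2\equiv0\bmod2$. As $\Tr e\tau=A^2/p(e)\equiv[x]\bmod4$, Lemma \ref{L4} gives
\begin{equation}\label{tO}
f^2+2sf+2(\si^2+\si+1)+2\eta s^2\equiv0\pmod4,
\end{equation}
where the last term comes from $\Tr e(\tau+\la_+^2)\equiv xs^2\bmod2$.

\emph{Types $(\mathrm O,\mathrm O)$.} By Lemma \ref{L4}, $\Tr e(\tau+\la_+^2)\equiv0\bmod4$. So $\si=x=1$, and $f^2\equiv2\bmod4$ by \eqref{tO}. But modulo $4$ this trace is $f^2+2f$ plus an unramified number, which is a contradiction.

For the next two pairs we note the following consequence of \eqref{ent}, valid for any $\Om$ in Lemma \ref{L4}. Replacing $\gamma$ by $\gamma+2\rho'\Om$, with $\tau$ fixed, adds $4\rho'\pr{\Om^2}{\la+\rho'\Om}$ to the left side of \eqref{sk}. This is zero when $\rho'\Om$ is $0$ or $\la$.

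\emph{Types $(\mathrm O,\mathrm O')$.} Now $f=0$, so \eqref{tO} shows that $\eta$ is even and $\si^2+\si+1=0$. Then $x=\si^2$, $\Om\sim\om^4$, and $e^\circ$ is proportional to $(-\phi,\xi,\xi^{-1})$, where $\xi$ is a primitive fifth root of unity and $\phi=\xi+\xi^{-1}$. From $\phi^2=1-\phi$ and $\phi^6=5-8\phi$ we find, for this vector and modulo $8$,
\[
\tfrac12\Tr e\log\hat e\equiv6-3\phi,\qquad\Tr e\tau=-\phi,\qquad\Tr e\tau^2\equiv-1.
\]
So $\Tr e\la_+\equiv4\phi$. The shift by $\rho\equiv\eta'\si$ only acts through $\tau$, and adds $4\eta'$. Thus \eqref{sk} reads $4(\phi+\eta'+\eta/2)\equiv0\bmod8$. This is false, since the reduction of $\phi$ is not in $\F_2$.

\emph{Types $(\mathrm O',\mathrm O')$.} Let $y=xs^2$, and let $a,b,\dots$ be attached to $\Om$. By \eqref{sk}, $\pr\Om\la=0$, that is $\si=y(\si^2+1/w)$. This curve is parametrized by $t=(w\si^2+1/s)^{-1}\notin\F_4$:
\[
\si=R/t^2,\qquad w=t^3R/S,\qquad y=t^2R^2,\qquad\text{where }R=1+t,\ S=1+t+t^2.
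\]
By \eqref{rho}, $e\equiv e^\circ\bmod8$. By the observation above, we may evaluate \eqref{sk} with $Q=[\Om]\hat e^\circ$. Dividing all traces by $[x]$, we find modulo $8$
\begin{align*}
\tfrac12\Tr Q\log\hat e&:\ -[a]-[b]+2[b']+4(p+q)c+4\big((a+bp^2)p(\Om)/x^3\big)^{1/4},\\
\Tr Q\tau&:\ [c]+2(1+[\si c]-[\si y])+4\big(c^2+c\,p(\Om)/x^2\big)^{1/4}\\
&\qquad+4\big(\si+\si^2y+cx^{-1/4}+(\si+y)\sqrt q+qy+p+y\big),\\
-2\Tr Q\tau^2&:\ 2[c']+4(c+xb+w+xy\si),\\
2\Tr Q(\tau+\la_+^2)&:\ 2[c]-2[t^2]+4s.
\end{align*}
So \eqref{sk} becomes $2([D]+\eta[h])+4(\Theta+\eta H)\equiv0\bmod8$, where
\begin{gather*}
D=t^{-2}+1+t^2+t^3+t^4,\qquad h=1+t^4,\\
\Theta^2=S^2(R^6/t+t^2/R),\qquad H=t^{-2}+t^{-1}+1+t+t^3.
\end{gather*}
This requires $D=\eta h$ and $\Theta+\eta H\in\{0,h\}$. If $\eta$ is even, then $t^6+t^5+t^4+t^2+1=0$ and $\Theta=t$. If $\eta$ is odd, then $t^3+t+1=0$, $\Theta+H=t^3$ and $h=t^5$. The requirement fails in both cases.

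\subsection{At least one even exponent}
Let $(X,2\eta)$ have type E, with $X=y\om+\om^2$, and let $a,b,\dots$ be attached to $X$. Then $y^2+y=x$ and $\si=y(\si^2+1/w)$. This curve is parametrized by $Z=y\si+\sqrt y\notin\F_4$. With $R=Z+1$, $S=Z^2+Z+1$ and $T=(Z^5+1)/R$, we have
\[
\sqrt y=\frac{ZR}S,\quad w=\frac{ZR}{S^2},\quad\si=\frac{ZS}{R^2},\quad a=\frac{Z^4}{R^2},\quad c=\frac1{S^2},\quad b=a+c,\quad q=\frac{Z^5T}{R^2S^4}.
\]
Modulo $8$, $\la_-\equiv\al-\al^2+4\al^3-2\al^4-\tau-2\tau^2$. At $e^\circ$, dividing all traces by $[x]$, we find modulo $8$
\begin{equation}\label{list}
\begin{aligned}
\Tr[X]\al&:\ -(1+2[\sqrt q]+4q)[a]+4(ayp/x^2)^{1/4}+4\pr X{\al_2}/x,\\
-\Tr[X]\al^2&:\ (1+4\sqrt q+4q)[b]+4(byp^2/x^2)^{1/4},\\
\Tr[X](4\al^3-2\al^4)&:\ 2[b']+4qa,\\
\Tr[X]\tau&:\ [c]+2+2[\si c]+4\big(\si+c(x^{-1/4}+s\sqrt q+q)+\sqrt y+ys\big),\\
-2\Tr[X]\tau^2&:\ 2[c']+4(1+x)c.
\end{aligned}
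\end{equation}
Put $t_1=\sqrt{ac}$, $t_2=\si c$, $t_3=x\si^4c$ and $t_4=1+t_1+t_2+t_3$. Adding up, we get $\Tr[X]\la_-\equiv[x](2[D]+4\Theta)$, where $D=t_4+a\sqrt q$ and
\begin{align*}
\Theta={}&qa+w+t_1+t_3+\pr X{\al_2}/x+\big(qt_2^2+t_3(t_4+c')+t_1t_2+t_1+t_2\big)^{1/2}\\
&+\big(yp(a+bp)/x^2+c^4/x+ab^2c+qa^2t_4^2\big)^{1/4}.
\end{align*}
We write a polynomial of $\F_2[Z]$ by reading its coefficients as the binary digits of a hexadecimal number; thus $Z^4+Z+1$ is $\mathtt{13}$. Substitution gives
\[
R^{12}S^2D^2=\mathtt{EA011},\qquad Z^2R^{24}S^{12}\Theta^4=\mathtt{1A646B173C5F9A51}.
\]
Next, $\Tr[X](\tau+\la_-^2)/[x]\equiv[c]-[\si^2/y]+2(1+\si c)\equiv-[h]+2H\bmod4$, where
\[
h=\frac{Z^4(Z^4+Z^3+1)^2}{R^6S^2},\qquad H=\frac{Z^7+Z^5+Z^4+Z^2+1}{R^3S^2}.
\]

\emph{Types $(\mathrm E,\mathrm E)$.} Let $2\eta$ and $2\tilde\eta$ be the exponents. We take the divided difference of $\Tr[X](F(2\eta)-1)/(8\eta)$. By Lemma \ref{L2}, this gives modulo $8$
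\[
\Tr[X]\big(\tau+\la_-^2+4(\eta+\tilde\eta)(\la_-\tau+\la_-^3)+4(\eta^2+\eta\tilde\eta+\tilde\eta^2)(\tau^2+\la_-^4)\big)\equiv0.
\]
In particular $h=0$, so $Z^4=Z^3+1$. Then $x=Z^{13}$, $y=Z^{12}$, $\si=Z^{14}$, and \eqref{ev} gives $\rho\equiv D=Z\bmod2$. By \eqref{list} and \eqref{shift}, $\Tr[X]\tau\equiv[x]([Z]+4Z^2)\bmod8$.

By \eqref{ev} again, $\la_-$ is congruent modulo $8$ to a constant vector plus $\mu[X]$ for some scalar $\mu$. We have $\mu\equiv-\Tr[X+\om]\la_-/[x]\bmod4$. Modulo $4$ the formulae \eqref{list} also hold for the special vector $X+\om$; with \eqref{shift}, they give $-\mu\equiv[Z^2]+2Z^6$. Hence $\Tr[X]\la_-^2\equiv3[xy]\mu^2\equiv[x](3[Z]+4Z^8)$. After division by $4[x]$, the displayed congruence becomes
\[
Z^3+(\eta+\tilde\eta)Z^{11}+(\eta^2+\eta\tilde\eta+\tilde\eta^2)Z^6=0.
\]
This is impossible, since $Z^6+Z^{11}=Z$.

\emph{Types $(\mathrm E,\mathrm O')$.} Let $1+2\eta'$ be the odd exponent, and let $a_\Om,b_\Om,c_\Om$ be attached to $\Om$. Modulo $4$, the numerator in \eqref{rho} is $[x](-[a_\Om]-[b_\Om]-[c_\Om]+2s+2b_\Om)$, and the quotient of $\Tr[X]e^\circ$ by the denominator is $1+2(y\si+ws)$. By \eqref{shift}, congruence \eqref{ev} becomes
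\[
2([D]-\eta[h]+\eta'[g])+4(\Theta+\eta H+\eta'G)\equiv0\pmod8,
\]
where $g=a_\Om+b_\Om+c_\Om=Z^9/(R^6S)$ and
\begin{align*}
G&=(a_\Om b_\Om+b_\Om c_\Om+c_\Om a_\Om)^{1/2}+s+b_\Om+g(y\si+ws)+g^2y\\
&=\frac{Z^{13}+Z^{12}+Z^9+Z^3+Z^2+Z+1}{R^{10}S^4}+\Big(\frac{Z^{13}T}{R^9S^3}\Big)^{1/2}.
\end{align*}
Reading $\eta$ and $\eta'$ modulo $2$, we must therefore have
\[
D+\eta h+\eta'g=0,\qquad K:=\Theta+\eta H+\eta'G+\eta\eta'\sqrt{hg}\ \in\ \F_2h+\F_2g.
\]
Let $P$ be the numerator of $(D+\eta h+\eta'g)^2$, with its factors $R$ removed. Let $\Pi=Z^2R^{24}S^{12}$ if $\eta'=0$, and $\Pi=Z^2R^{40}S^{16}$ if $\eta'=1$. The table gives $P$ and the remainders $r_0,r_1,r_2$ of $\Pi K^4$, $\Pi h^4$, $\Pi g^4$ modulo $P$.
\[
\begin{array}{c|r|rrr}
(\eta,\eta')&P&r_0&r_1&r_2\\ \hline
(0,0)&\mathtt{EA011}&\mathtt{61FA2}&\mathtt{1ADD2}&\mathtt{C6A7}\\
(1,0)&\mathtt{6F051}&\mathtt{D6DF}&\mathtt{2A0A3}&\mathtt{C019}\\
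(0,1)&\mathtt{A001}&\mathtt{1774}&\mathtt{220A}&\mathtt{56A0}\\
(1,1)&\mathtt{19A2045}&\mathtt{C7C526}&\mathtt{50DF1E}&\mathtt{B4102A}
\end{array}
\]
In each row, Euclid's algorithm shows that $P$ is coprime to $r_0$, $r_0+r_1$, $r_0+r_2$ and $r_0+r_1+r_2$. The two conditions are therefore incompatible, and Proposition \ref{P1} is proved.

\begin{remark}
The computations of this section were carried out by hand. As a control, the left sides of \eqref{sk} and \eqref{ev} were also evaluated directly modulo $8$ in the coordinates $e=\zeta+z\zeta^2$, at the point $t^3+t+1=0$ and at both Galois orbits of $Z\in\F_8\setminus\F_2$. The values agree with the formulae above.
\end{remark}

\section{The three remaining families}

\subsection{Rational zeros at the prime 3}

\begin{lemma}\label{L5}
If $k\ne l$ and $k\equiv l\equiv12\bmod24$, then $\cZ_k\cap\cZ_l$ contains no rational number.
\end{lemma}

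Suppose that it contains $x\in\Q$. We use Lemma \ref{L1} with $p=3$. The $e_j$ are the roots of $X^4+2AX^2+4BX-A^2/3$, and $t_j=3\tau_j/8$.

Assume first that $v(x)\ge2$, and scale so that $4B=-1$; then $v(A)\ge2/3$. Since $e_j^3t_j^2=\frac{27}{16}(e_j^3+Ae_j+B)$, we have $\Phi_m\equiv\sum e_j^m\bmod3^{3/2}$. With $\mu=m/3$, Waring's formula gives
\[
\sum e_j^m\equiv3\Big(1+\frac{\mu(\mu-2)(\mu-3)}2\Big(\frac x9\Big)^2\Big)\pmod9.
\]
The coefficient of $(x/9)^2$ is $0$ or $1$ modulo $3$, so $\Phi_m\ne0$.

Assume now that $v(x)\le1$, and scale so that $A^2=3$. Then $e_j=i^j(1+\pi_j)$ with $i^2=-1$ and $v(\pi_j)\ge1/4$, and $v(t_j)=3/2$. Put $\ell_j=\log(1+\pi_j)$, so that $e_j^m=(-1)^j\exp(m\ell_j)$. On the disc $v(w)\ge1/2$, equation \eqref{fe3} is a contraction, as in Lemma \ref{L2}. It shows that $W_m(\tau_j)$ is given by a series in $1+\sqrt3\,m\,\cO[[m]]$, and is congruent to $\Av(1+2w)^{2m}$ modulo $3^{3/2}m$. As $3\mid m$, we get $W_m(\tau_j)\equiv1+2m\tau_j\bmod3m$.

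If $v(x)\le0$, then $v(B)\ge3/4$. Both $\pi_j$ and $\tau_j$ equal $(-1)^jA+o(A)$, and $\ell_j=2(-1)^jA+o(A)$. So $\Phi_m=16mA+o(mA)\ne0$.

If $v(x)=1$, then $v(B)=1/4$ and $\ell_j=-\frac13B^3i^{3j}(1+O(\sqrt3))$. The function $\sum(-1)^j\exp(n\ell_j)W_n(\tau_j)$ vanishes at $n=0$, $m$ and $m'$. Its second divided difference is
\[
\tfrac12\sum(-1)^j\ell_j^2+\tfrac16(m+m')\sum(-1)^j\ell_j^3+O(3^{-1/4}).
\]
The first term has valuation $-1/2$, and the second is integral because $\sum(-1)^ji^{9j}=0$. This is a contradiction.

\subsection{An expansion at the prime 7}
From now on $p=7$. By the congruences of Kummer and von Staudt, $E_k\equiv E_4^aE_6^b\bmod7$, where $4a+6b=k$ and $a\le2$. So all roots of $\varphi_k$ reduce to $1728$. For $x\in\cZ_k$ we may thus take $A=-5$ and $\beta:=v(B)>0$. Then $c_2=1$, and we put
\[
\gamma=c_3/2=-B/14,\qquad\Gamma=\gamma^2=-125/(196x).
\]
What follows is an explicit form of congruences of the kind studied by Katz \cite{Ka} at supersingular points.

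The formal group of the curve has a $7$-typical parameter $t$ over $\Z_7[A,B]$ \cite[\S\S15--16]{Ha}. Its logarithm is $u=\sum_{r\ge0}\ell_rt^{7^r}$, with $\ell_0=1$, $\ell_1=\gamma$, and $7\ell_r=\sum_{i<r}\ell_iv_{r-i}^{7^i}$ for certain isobaric $v_i\in\Z_7[A,B]$. The reduction is supersingular, so $v_2$ is a unit. For $\beta\ge1/6$ it follows that $v(\ell_2)=-1$, and $v(\ell_r)\ge1-r$ for $r\ge3$. Write $\wp(u)\,du=\sum_{i\ge-1}u_it^{i-1}dt$, with $u_i\in\Z_7[A,B]$. Taking the residue of $\wp(u)u^{1-k}du$, we get
\begin{equation}\label{lag}
(k-2)!\,c_{k/2}=\sum u_i\,\Big(k-2+\sum_{r\ge1}a_r\Big)!\,\prod_{r\ge1}\frac{(-\ell_r)^{a_r}}{a_r!},
\end{equation}
the sum being over the integers $a_r\ge0$ such that $i:=k-1-\sum(7^r-1)a_r\ge-1$.

By homogeneity $u_1=0$, and $B$ divides $u_i$ if $i\equiv1\bmod4$. Let $b_n$ be the value of $u_{4n-1}$ at $B=0$. After replacing $t$ by the formal sum of $t$ and a multiple of $A^{12}t^{49}$, we may assume that $7\mid b_{12}$. Then, modulo $7$,
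\begin{equation}\label{bn}
(b_0,\dots,b_{23})\equiv(1,1,5,4,1,2,6,2,6,0,6,5,0,4,4,5,0,1,5,2,0,6,3,0).
\end{equation}
Indeed, the differential equation of $\wp$ gives $(4n+1)(2n-3)b_n\equiv3\sum_{0<i<n}b_ib_{n-i}$ for $n\ge2$. This is an equality for $n<12$, which also shows that $b_9\equiv14\bmod49$. It leaves only $b_{19}$ undetermined. For that we use the identity $2i\,\wp((1+i)u)=\wp(u)+A/\wp(u)$, valid when $B=0$. Multiplication by $1+i$ maps $t$ to $(1+i)t(1+\kappa t^{48}+O(t^{96}))$ with $\kappa$ integral, so
\[
\sum_{0<j\le n}b_{n-j}\big((3^j-1)b_j+\kappa(4j-50)3^jb_{j-12}\big)\equiv0\qquad(2\le n<24),
\]
where $b_j=0$ for $j<0$. The cases $n=12$ and $n=19$ give $\kappa\equiv1$ and $b_{19}\equiv2$.

\subsection{Zeros with $\beta<1$}

\begin{lemma}\label{L6}
Let $x\in\cZ_k$. Then $\beta\ne1/2$. If $k\equiv2\bmod7$, then $\beta\notin[1/6,5/6]$.
\end{lemma}

Suppose the contrary, and put $\kappa_r=(1-\beta)(7^r-1)/6-r+1$. Then $\kappa_2\ge1/3$, $\kappa_r>r-1$ for $r\ge3$, and $\kappa_2=3$ if $\beta=1/2$. The valuation of a term of \eqref{lag}, less $\beta(k-1)/6$, is at least
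\begin{equation}\label{val}
v(C)+v((i-1)!)+v(u_i)-\beta i/6+\sum_{r\ge2}\kappa_ra_r,
\end{equation}
with equality if $a_r=0$ for $r\ge2$. Here $C$ is the multinomial coefficient with parts $i-1,7a_1,7^2a_2,\dots$. For $i=-1$, the first two summands are to be replaced by $v(C')-v(M)-1$, where $C'$ is the multinomial coefficient with parts $7^{r-1}a_r$, and $M$ is the sum of these parts.

Let $i_0=7$, $3$ or $-1$ according as $k\equiv2$, $4$ or $0\bmod6$, and write $i=i_0+6j$. The number $u_{i_0}$ is a unit. We show that the term with $j=0$ and $a_2=a_3=\dots=0$ dominates, which is the required contradiction.

For $i_0=7$, this follows from $v((i-1)!)\ge6j/7$.

For $i_0=3$, by \eqref{val} another term can compete only if $\beta\ge3/4$, $a_r=0$ for $r\ge3$, and $(i,a_2)$ is $(27,0)$, $(27,1)$ or $(39,0)$. Then $k\equiv2\bmod7$, so $a_1\equiv5$, $4$ or $3\bmod7$ respectively. In each case $7$ divides $C$, and the term does not compete.

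For $i_0=-1$ and $j\ge1$, we have $1+v((6j-2)!)+v(u_i)>5j/6$; the case $j=6$ uses $7\mid b_9$. For $j=0$, choose $r$ minimal with $v(a_r)\le v(k)$. Then $v(C')-v(M)\ge-v(k)-(r-1)$, whereas the main term gives $-v(k)$. The loss $r-1$ is less than $\sum\kappa_ra_r$, except perhaps when $r=2$, $a_3=a_4=\dots=0$ and $\beta\ne1/2$. But then $7\mid a_1$ and $a_2\equiv5\bmod7$, so $\kappa_2a_2>1$.

\subsection{Zeros with $\beta\ge1$}
These are the zeros for which $\Gamma$ is integral.

\begin{lemma}\label{L7}
For each $k_0$ in the table below, there is a series $\Xi(\nu,\Gamma)\in\Z_7\langle\nu,\Gamma\rangle$ such that $\Xi(n,\Gamma)=0$ at all non-elliptic zeros of $E_{k_0+48n}$ with $\beta\ge1$. Its reduction modulo $7$ is, up to a non-zero constant,
\[
\begin{array}{c|c||c|c}
k_0&\Xi&k_0&\Xi\\ \hline
4,\ 10,\ 28,\ 34&1&32&\Gamma^2+\Gamma+4\\
12,\ 20&\Gamma-1&44&5\Gamma^3+2\Gamma^2+6\Gamma+5\\
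18,\ 26&\Gamma-3&36&2\Gamma^3+5\Gamma^2+\Gamma+2+\kappa\nu(\Gamma^7-1)\\
2,\ 42&\Gamma^3&&
\end{array}
\]
For $k_0=12$ and $20$ we have $\Xi\equiv c_{k_0/2}+7\kappa\nu J_{k_0}\bmod49$, where
\[
J_{12}=5+3\Gamma^4+6\Gamma^5,\qquad J_{20}=1+5\Gamma+3\Gamma^4+6\Gamma^5.
\]
In these formulae $\kappa$ denotes a unit of $\Z_7$ depending on $k_0$.
\end{lemma}

Let $k=k_0+48n$. Divide \eqref{lag} by $M_n=(k-2+n)!\,(-\ell_2)^n/n!$, and put $a_2=n-j$. The general term is the value at $\nu=n$ of the rational function
\begin{equation}\label{term}
u_i\,\frac{\nu(\nu-1)\cdots(\nu-j+1)}{(-\ell_2)^j}\,\frac{(49\nu+k_0-2-j+\sum_{r\ne2}a_r)!}{(49\nu+k_0-2)!}\prod_{r\ne2}\frac{(-\ell_r)^{a_r}}{a_r!},
\end{equation}
where $i=k_0-1+48j-\sum_{r\ne2}(7^r-1)a_r\ge-1$. Let $\Xi$ be the sum of these functions over all $j\ge0$ and all admissible $a_r$.

The Gauss valuation of \eqref{term} in $(\nu,\gamma)$ is at least $j-\lceil j/7\rceil-\lceil j/49\rceil-(j+1)/3$. This tends to infinity, and exceeds $1$ for $j\ge7$. For $j\le6$ we have $a_r=0$ for $r\ge3$, and the terms with a given $j$ add up to
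\begin{equation}\label{small}
\prod_{0\le h<j}\frac{\nu-h}{-\ell_2(49\nu+k_0-2-h)}\ \sum_au_{k_0-1+48j-6a}\binom{49\nu+k_0-2-j+a}{a}(-\gamma)^a.
\end{equation}

We claim that $M_n\,\Xi(n)=(1-7^{k-2})(k-2)!\,c_{k/2}$. The terms with $j\le n$ give \eqref{lag}. A term with $j>n$ vanishes at $\nu=n$, unless $a_0:=1-k-\sum a_r$ is $\ge0$. In that case a zero cancels a pole, and $M_n$ times its value is
\[
-\frac1{49}\,u_i\,(-a_2-1)!\,\ell_2^{a_2}\prod_{r\ge0,\ r\ne2}\frac{(-\ell_r)^{a_r}}{a_r!}.
\]
Consider a circle on which $v(t)$ is slightly less than $1/48$, so that $\ell_2t^{49}$ is the dominant term of $u$. The last expressions add up to $-(k-2)!/49$ times the residue of $\wp(u)u^{1-k}du$ along this circle. The zeros of $u$ inside it are the $7$-torsion points $P$, and $\sum_P\wp(u+P)=49\wp(7u)$. The residue is therefore $7^kc_{k/2}$, which proves the claim.

It remains to evaluate \eqref{small} by means of \eqref{bn}. Modulo $7$, the part $j=0$ is $c_{k_0/2}$, and the parts $j\ge1$ vanish when $k_0\ne2$. For $k_0=44$ and $j=1$ this uses $7\mid b_{23}$. When $k_0\in\{12,20,36\}$, the parts $j\ge2$ vanish modulo $49$, and the part $j=1$ is $7\kappa\nu J_{k_0}$, with $J_{36}=\Gamma^7-1$; moreover $c_{18}\equiv7(2\Gamma^3+5\Gamma^2+\Gamma+2)\bmod49$. When $k_0=2$, the claim gives $\Xi(0)=0$. The only term which depends on $\nu$ modulo $7$ is then the one with $j=1$ and $a=7$, a unit multiple of $\nu\gamma^7$. We obtain the lemma on dividing $\Xi$ by $\gamma$ if $k_0\equiv2\bmod4$, by $\nu$ if $k_0=2$, and by $7$ if $k_0=36$.

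\subsection{Proof of Theorem \ref{T1}}
Suppose that the Galois-stable set $\cZ=\cZ_k\cap\cZ_l$ is not empty. We use Proposition \ref{P1}, noting that the congruences in $a)$ exclude those in $b)$ and $c)$.

Assume first that kind $c)$ occurs. Then $\cZ$ has $2$ or $3$ elements, so $2\beta\in\frac12\Z\cup\frac13\Z$ for each of them. Since $l\equiv2\bmod7$, Lemma \ref{L6} gives $\beta\ge1$. Since $l\equiv2\bmod8$ and there are at least two such zeros, Lemma \ref{L7} shows that $l\equiv2$ or $42\bmod48$, and that $\Gamma$ reduces to $0$ at all of them. But $k\equiv4\bmod8$, and none of the corresponding polynomials of the table is divisible by $\Gamma^2$. This is a contradiction.

So $\cZ$ consists of one rational number, and $\Gamma\in\Z_7$ by Lemma \ref{L6}. Kind $b)$ is impossible, because the class $28$ has no such zero, and $3$ is not a root of $\Gamma^2+\Gamma+4$ in $\F_7$.

We are left with kind $a)$. The polynomials for $k_0=4$, $28$ and $44$ have no root in $\F_7$. So $k$ and $l$ are $\equiv12$, $20$ or $36\bmod48$. By Lemma \ref{L5} one of them, say $k$, is $\equiv20$, and hence $\Gamma\equiv1\bmod7$. The polynomial for $k_0=36$ takes the value $3$ there, so $l\not\equiv36$. For $k_0=20$ we have $J_{20}(1)\equiv1$, so $\Xi(n,\Gamma)-\Xi(n',\Gamma)$ has valuation $1+v(n-n')$, and $l\not\equiv20$.

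Thus $l\equiv12\bmod48$. Then $k\not\equiv l\bmod16$, so $k=20$. As $c_{10}$ is proportional to $242+1455c_3^2$, we get $\Gamma=-121/2910$. At this point $c_6=(2+12\Gamma)/39$ has valuation exactly $1$, while $J_{12}(1)\equiv0\bmod7$. So the series $\Xi$ for $k_0=12$ is not zero modulo $49$. This last contradiction proves Theorem \ref{T1}.

\section{Common zeros of iterated derivatives}

\subsection{Irreducibility of the derivatives}
Let $\mathrm D=q\,d/dq$, and let $P_{k,r}\in\Q[X,Y,Z]$ be the polynomial such that $\mathrm D^rE_k=P_{k,r}(E_2,E_4,E_6)$. By \cite[Lemma 17 and Remark 11]{GO},
\begin{equation}\label{tay}
P_{k,r}(E_2+T,E_4,E_6)=\sum_{j=0}^r\kappa_j\,\mathrm D^{r-j}E_k\,T^j,\qquad\kappa_j=\binom rj\prod_{i=1}^j\frac{k+r-i}{12},
\end{equation}
with the extra term $\kappa_rT^{r+1}/(r+1)$ when $k=2$.

\begin{lemma}\label{L8}
If $r\ge1$ or $k=2$, then $P_{k,r}$ is irreducible in $\C(Y,Z)[X]$.
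\end{lemma}

For $k\ge4$, the polynomial \eqref{tay} satisfies Eisenstein's criterion over $\C[[q]]$. For $k=2$ and $r\ge1$, its Newton polygon shows that it is the product of irreducible factors of degrees $r$ and $1$ over $\C((q))$. If $P_{2,r}$ were reducible, it would thus have a factor of degree $1$ in $X$. This factor may be taken monic and isobaric, so it is $X$. Then \eqref{tay} would vanish at $q=0$, $T=-1$. But at $q=0$ it is proportional to $T^r(T+r+1)$.

\subsection{Proof of Theorem \ref{T2}}
Suppose that $E_k^{(r)}$ and $E_l^{(s)}$, with $(k,r)\ne(l,s)$, vanish at a non-elliptic point $z$. Gun and Oesterl\'e deduced from a theorem of Chudnovsky that two non-associated irreducible elements of $\overline\Q[X,Y,Z]$ cannot both vanish at $(E_2(z),E_4(z),E_6(z))$ \cite[Proposition 2]{GO}. So $P_{k,r}$ and $P_{l,s}$ have a common irreducible factor $R$ which vanishes there.

If $R$ does not involve $X$, all coefficients of \eqref{tay} vanish at $z$. Then $k\ge4$, and $r=0$ because the non-elliptic zeros of $E_k$ are simple. Likewise $l\ge4$ and $s=0$, which contradicts Theorem \ref{T1}.

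If $R$ involves $X$, Lemma \ref{L8} shows that the two polynomials \eqref{tay} become equal when made monic. Reducing modulo $q$, we find that $k,l\ge4$ and $r=s\ge1$. The coefficients of $qT^{r-1}$ give $B_k=B_l$. Since $|B_k|$ increases strictly for $k\ge6$, this means $\{k,l\}=\{4,8\}$. The coefficients of $qT^0$ then give $(k+1)\cdots(k+r-1)=(l+1)\cdots(l+r-1)$, so $r=1$. One of the two pairs is therefore $(8,1)$, and Theorem \ref{T2} follows.

\begin{thebibliography}{99}
\bibitem{Be} F. Beukers, \emph{On a sequence of polynomials}, J. Pure Appl. Algebra 117/118 (1997), 97--103.
\bibitem{BBG} J. M. Borwein, P. B. Borwein and F. G. Garvan, \emph{Some cubic modular identities of Ramanujan}, Trans. Amer. Math. Soc. 343 (1994), 35--47.
\bibitem{CJ} L. Chiriac and A. Jorza, \emph{Lacunary recurrences and $2$-adic properties of Eisenstein series}, arXiv:2605.09738.
\bibitem{CST} R. Coleman, G. Stevens and J. Teitelbaum, \emph{Numerical experiments on families of $p$-adic modular forms}, in: Computational perspectives on number theory, Amer. Math. Soc., 1998.
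\bibitem{FGL} W. Frendreiss, J. Gao, A. Lei, A. Woodall, H. Xue and D. Zhu, \emph{A Stieltjes separation property of zeros of Eisenstein series}, Kyushu J. Math. 76 (2022), 407--439.
\bibitem{Ge} E.-U. Gekeler, \emph{Some observations on the arithmetic of Eisenstein series for the modular group $\mathrm{SL}(2,\Z)$}, Arch. Math. 77 (2001), 5--21.
\bibitem{Go} O. E. Gonz\'alez, \emph{Irreducibility of the zero polynomials of Eisenstein series}, Arch. Math. 119 (2022), 351--358.
\bibitem{GKP} T. Griffin, N. Kenshur, A. Price, B. Vandenberg-Daves, H. Xue and D. Zhu, \emph{Monomials of Eisenstein series}, J. Number Theory (2021).
\bibitem{GO} S. Gun and J. Oesterl\'e, \emph{Critical points of Eisenstein series}, Mathematika 68 (2022), 259--298; numbering as in arXiv:2001.10457.
\bibitem{Ha} M. Hazewinkel, \emph{Formal groups and applications}, Academic Press, 1978.
\bibitem{Ka} N. M. Katz, \emph{Divisibilities, congruences, and Cartier duality}, J. Fac. Sci. Univ. Tokyo 28 (1981), 667--678.
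\bibitem{N} H. Nozaki, \emph{A separation property of the zeros of Eisenstein series for $\mathrm{SL}(2,\Z)$}, Bull. London Math. Soc. 40 (2008), 26--36.
\bibitem{RSD} F. K. C. Rankin and H. P. F. Swinnerton-Dyer, \emph{On the zeros of Eisenstein series}, Bull. London Math. Soc. 2 (1970), 169--170.
\end{thebibliography}
\end{document}
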